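# Semiparametric Efficiency with Predictors of Arbitrary Persistence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study predictive regressions and vector autoregressions whose innovations are i.i.d. with an unknown law. There may be any fixed number of predictors, with roots anywhere in the closed unit disc and of any multiplicity. Uniformly over this parameter space, the model is asymptotically equivalent to one Gaussian experiment: a Gaussian autoregression together with a Gaussian side regression that carries the excess Fisher information. Not knowing the innovation density costs exactly the sample mean of the side regression. A randomized transformation of the data, which uses neither the coefficients nor the innovation law, produces a sample from this experiment up to a vanishing total variation error. It follows that, for any composite hypothesis and any weighting of the alternatives, a single test controls size uniformly over persistence and attains the semiparametric power envelope at every regular density. Its weighted average power is asymptotically never below that of the best Gaussian test.

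## 1 Introduction

Optimal inference in predictive regressions has mostly been developed for one nearly integrated predictor and Gaussian innovations; see Cavanagh et al. (1995), Campbell and Yogo (2006), Jansson and Moreira (2006) and Elliott et al. (2015). Werker and Zhou (2020) showed that i.i.d. non-Gaussian innovations permit more power. They derived the envelope for asymptotically invariant tests when a scalar predictor has root $1+c/T$ with $c$ given, and they proposed rank-based tests. They left open whether a test that does not know the density can reach the envelope. They also conjectured that their test with Gaussian scores never loses to the Gaussian procedure, as in Chernoff and Savage (1958).

A broader question lies behind both problems. Applications involve several predictors, and one does not know whether these are stationary, integrated, cointegrated or somewhere in between. Each configuration has its own rates and its own limit experiment, and no pretest separates them uniformly. What is the best possible inference when both the persistence and the innovation law are unknown?

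We answer this question for non-explosive vector autoregressions of any fixed dimension and order. Let $\Sigma$ be the innovation variance and $J$ the Fisher information for location. The data are asymptotically worth exactly a Gaussian autoregression with variance $\Sigma$, plus a second Gaussian regression on the demeaned regressors with precision $J-\Sigma^{-1}$. This holds in Le Cam's sense over the whole parameter space. It therefore covers tests, confidence sets and estimators at once, and it includes repeated, seasonal and nearly coinciding roots.

The key idea is to avoid identifying limits. After normalization by the expected Gram matrix, every non-explosive autoregression has negligible leverage and a nondegenerate sample Gram matrix. Both facts follow from one inequality for impulse responses. The likelihood is then close to a quadratic that can be estimated, and whose law is close to that of the Gaussian likelihood. We turn this closeness in law into closeness in total variation by perturbing the estimated likelihood slightly and simulating Gaussian data that match it.

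The contribution has three parts.

First, Theorem 3.1 gives the global equivalence, both for a known density and for a least favorable mixture of densities. It bounds all procedures, with no invariance restriction.

Second, Theorem 3.2 gives one transformation of the data that realizes the equivalence at every regular density simultaneously. Its validity needs only slightly more than two moments.

Third, Theorem 4.1 gives a test that attains the envelope with unknown persistence and has the Chernoff–Savage property. This settles the attainability question of Werker and Zhou and extends it to any number of predictors.

Earlier efficiency results are local to a specified root configuration. Adaptation goes back to Bickel (1982) and, for stationary time series, to Kreiss (1987) and Drost et al. (1997). Nonstationary likelihoods are treated by Jeganathan (1995) and Ling and McAleer (2003). Semiparametric envelopes are obtained for the unit root problem by Jansson (2008) and Zhou et al. (2019), and for cointegration rank by Hallin et al. (2016) and Zhou (2023). The last paper attains its envelope with estimated scores. The demeaned form of our side regression is the finite-sample counterpart of the Brownian bridges of Zhou et al. (2019), Werker and Zhou (2020) and Zhou (2023).

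Uniform results, on the other hand, have concerned validity rather than semiparametric efficiency. Mikusheva (2007) and Magdalinos and Petrova (2025) treat one persistent root, the latter including explosive values. Holberg and Ditlevsen (2023) treat vector autoregressions with martingale difference errors, but exclude seasonal roots and Jordan blocks near the unit circle. Global Gaussian approximation of experiments originates with Le Cam (1985, 1986), and Grama and Neumann (2006) prove an equivalence theorem for stationary nonparametric autoregression. We know of no earlier equivalence or semiparametric efficiency result that is uniform over all non-explosive roots.

Our results have limits. Like Werker and Zhou, we assume i.i.d. innovations and a zero initial state. Our tuning sequences come from a diagonal argument, and we make no claim about small-sample performance. The Chernoff–Savage property is proved for our test, not for their rank test.

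Section 2 introduces the model and its sample moments. Section 3 eliminates the innovation law, and Section 4 eliminates the persistence parameters. Section 5 concludes. The appendices contain the proofs.

## 2 Model

We observe $y_1,\dots,y_T\in\mathbb R^k$ generated by

$$y_t=a\tau_t+Bx_{t-1}+\varepsilon_t=\theta z_t+\varepsilon_t, \tag{1}$$

$$x_t=A_0x_{t-1}+Gy_t,\qquad x_0=0. \tag{2}$$

Here $\tau_t\in\mathbb R^d$ is deterministic, $x_t\in\mathbb R^p$, and $z_t=(\tau_t',x_{t-1}')'\in\mathbb R^m$. The parameter is $\theta=(a,B)\in\mathbb R^{k\times m}$. The matrices $A_0$ and $G$ are known. The innovations are i.i.d. with law $F$, and $P_{\theta,F}$ denotes the law of the data.

**Assumption 1.**

(a) The matrix $(G,A_0G,\dots,A_0^{p-1}G)$ has rank $p$.

(b) The first coordinate of $\tau_t$ is 1, the vectors $\tau_1,\dots,\tau_d$ are linearly independent, and $\tau_{t+1}=D_0\tau_t$ for a matrix $D_0$ whose eigenvalues have modulus one.

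A vector autoregression of any order has this form, with $x_t$ the stacked lags. A predictive regression for a return $r_t$ has $y_t=(r_t,x_t')'$, $A_0=0$ and $G=(0,I_p)$. Part (b) allows constants, polynomial trends and seasonal terms.

The predictors have autoregressive matrix $A=A_0+GB$. For integers $M\ge1$ put

$$\Theta_T^M=\{\theta:\ \operatorname{spr}(A)\le1+M/T,\ |Ga|\le M\}, \tag{3}$$

where spr is the spectral radius and $|\cdot|$ is the Euclidean or Frobenius norm. Neither the norm of $A$ nor its Jordan structure is restricted. In a predictive regression, the coefficients of the return equation are unrestricted. The innovation laws are taken from

$$\mathcal U_M=\{F:\ E\varepsilon=0,\ E|\varepsilon|^{2+1/M}\le M,\ \Sigma_F\succeq I/M\}, \tag{4}$$

where $\Sigma_F=\operatorname{Var}\varepsilon$. Both families increase with $M$, and $\mathcal U_M$ is weakly compact. Efficiency statements require some smoothness.

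**Assumption 2.** $F\in\bigcup_M\mathcal U_M$ has a positive density $f$, and $\sqrt f$ has a square integrable weak gradient.

Let $\mathfrak F$ be the set of such laws. For $F\in\mathfrak F$, let $\ell=-\nabla f/f$ and $J_F=E\ell\ell'$. Integration by parts gives $E[\psi(\varepsilon)\ell(\varepsilon)']=E\nabla\psi(\varepsilon)$ for every $C^1$ function $\psi$ with bounded gradient. Hence $h(e)=\ell(e)-\Sigma_F^{-1}e$ satisfies

$$Eh(\varepsilon)=0,\qquad Eh(\varepsilon)\varepsilon'=0,\qquad K_F:=\operatorname{Var}h(\varepsilon)=J_F-\Sigma_F^{-1}. \tag{5}$$

Write $\lambda_F=(\Sigma_F,K_F)$. We say that $F_T\to F$ *regularly* if these laws eventually lie in $\mathfrak F\cap\mathcal U_M$ for one $M$, $F_T\Rightarrow F$, and $J_{F_T}\to J_F$.

**Remark 2.1 (Gaussian $F$).** We have $K_F=0$ if and only if $\ell(e)=\Sigma_F^{-1}e$, that is, if and only if $F$ is Gaussian.

Throughout, sums over $t$ run from 1 to $T$, a bar denotes a sample mean, $\tilde z_t=z_t-\bar z$, and $|v|_K^2=v'Kv$. Total variation distance is denoted by $\|\cdot\|$.

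### 2.1 Local perturbations

Let $\Gamma=\sum_tE z_tz_t'$, computed at $\theta$ with $N(0,I)$ innovations. This matrix is invertible for $T>m$ (Appendix B). Put

$$w_t=\Gamma^{-1/2}z_t,\qquad \tilde w_t=w_t-\bar w,\qquad W=\sum_tw_tw_t'.$$

The *local coordinate* of a parameter $\vartheta$ around $\theta$ is $u=(\vartheta-\theta)\Gamma^{1/2}$, so that $(\vartheta-\theta)z_t=uw_t$. This one normalization replaces all the usual rates.

To perturb $F\in\mathfrak F$, take $\eta\in\mathbb R^k$ and tilt $f$ to the density

$$g_\eta(e)\ \propto\ f(e)\{1-\tanh(\eta'\Sigma_F^{-1}e)\}. \tag{6}$$

Let $F_\eta$, with density $f_\eta$, be this law shifted to have mean zero.

**Proposition 2.1.** *As $\eta\to0$, $F_\eta\to F$ regularly. As $(v,\eta)\to0$,*

$$\int\Big(\sqrt{f_\eta(e-v)}-\sqrt{f(e)}-\tfrac12\{v'\ell(e)+\eta'h(e)\}\sqrt{f(e)}\Big)^2de=o(|v|^2+|\eta|^2). \tag{7}$$

### 2.2 Sample moments

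Let $\xi_t=(\varepsilon_t',h_t')'\in\mathbb R^{2k}$ be i.i.d. with mean zero, where $h_t$ is an auxiliary variable. Because $z_t$ contains a constant, $T^{-1/2}=\iota'w_t$ for a nonrandom unit vector $\iota$. Define

$$\Xi_T=\Big(\iota,\ W,\ \sum_t\xi_tw_t'\Big).$$

The quantities $\sqrt T\bar w=W\iota$ and $\sqrt T\bar\xi=\sum_t\xi_tw_t'\iota$ are continuous functions of $\Xi_T$. Moreover,

$$\tilde w_t=(I-W\iota\iota')w_t. \tag{8}$$

Two sequences of random elements *merge* if both are tight and they have the same weak limit along every subsequence on which one of them converges.

**Proposition 2.2.** *Let $\theta_T\in\Theta_T^M$. Let the law of $\xi_t$ depend on $T$, with $\sup_TE|\xi_t|^{2+\kappa}<\infty$ for some $\kappa\in(0,1]$. Suppose $\operatorname{Var}\xi_t\to\Omega$, where the upper left $k\times k$ block of $\Omega$ is positive definite. Then:*

*(i) $\max_t|w_t|=o_P(1)$ and $E\sum_t|w_t|^2=O(1)$.*

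*(ii) $\Xi_T$ merges with its counterpart $\Xi_T^*$, computed at the same $\theta_T$ from i.i.d. $N(0,\Omega)$ vectors.*

*(iii) $W^{-1}=O_P(1)$.*

*If the law of $\xi_t$ does not depend on $T$, finite variance suffices for $h_t$.*

Since the sequence $\theta_T$ is arbitrary, these statements are uniform over $\Theta_T^M$. The same applies to later statements made along sequences.

## 3 Eliminating the nuisance parameter $F$ by asymptotic equivalence

We first identify a Gaussian experiment equivalent to the model (Section 3.1). We then estimate its likelihood from the data (Section 3.2) and convert that estimate into a Gaussian sample (Section 3.3).

### 3.1 A Gaussian representation of the experiment

Let $\lambda=(\Sigma,K)$ with $\Sigma\succ0$ and $K\succeq0$. In the *benchmark experiment* $\mathcal G_T(\lambda)$ one knows $\lambda$ and observes

$$y_t=\theta z_t+\varepsilon_t,\qquad y_t^+=K^{1/2}\theta\tilde z_t+\zeta_t^+,\qquad t=1,\dots,T. \tag{9}$$

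The regressors follow (2), and the variables $\varepsilon_t\sim N(0,\Sigma)$ and $\zeta_t^+\sim N(0,I_k)$ are all independent. Denote the law of these data by $Q_{\theta,\lambda}$. The log-likelihood ratio in local coordinates is exactly

$$\mathcal L_T(u;h,\lambda)=\sum_t\big\{(uw_t)'\Sigma^{-1}\varepsilon_t+(u\tilde w_t)'h_t\big\}-\frac12\sum_t\big\{|uw_t|^2_{\Sigma^{-1}}+|u\tilde w_t|_K^2\big\}, \tag{10}$$

with $h_t=K^{1/2}\zeta_t^+$.

Let $\mathcal G_T^0(\lambda)$ be the same experiment with $z_t$ in place of $\tilde z_t$, and let $\mathcal L_T^0$ be (10) with $w_t$ in place of $\tilde w_t$. Then $\mathcal G_T(\lambda)$ is equivalent to $\mathcal G_T^0(\lambda)$ with the sample mean $\bar y^+$ discarded.

The likelihood of the original model has a similar form.

**Proposition 3.1.** *Let $F\in\mathfrak F$ and $\theta_T\in\Theta_T^M$, and let $(u,\eta)=(u_T,\eta_T)$ be bounded. Under $P_{\theta_T,F}$, the likelihood ratio*

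$$L_T(u,\eta)=dP_{\theta_T+u\Gamma^{-1/2},\,F_{\eta/\sqrt T}}\big/dP_{\theta_T,F}$$

*is uniformly integrable. With $h_t=h(\varepsilon_t)$ and $\mathcal M_T(\eta)=\sqrt T\eta'\bar h-\frac12|\eta|^2_{K_F}$,*

$$\log L_T(u,\eta)=\mathcal L_T(u;h,\lambda_F)+\mathcal M_T(\eta+\sqrt T u\bar w)+o_P(1). \tag{11}$$

*For $\eta=0$, the right side is $\mathcal L_T^0(u;h,\lambda_F)+o_P(1)$.*

Averaging over a wide range of $\eta$ should remove the dependence of the second term on $u$. Accordingly, let $\pi_r$ be the uniform law on the ball $\{|\eta|\le r\}$ and put

$$\bar P_\theta^{\,r}=\int P_{\theta,F_{\eta/\sqrt T}}\,\pi_r(d\eta).$$

For two experiments indexed by $\Theta_T^M$, the deficiency of $(P_\theta)$ relative to $(Q_\theta)$ is $\inf_{\mathsf T}\sup_\theta\|\mathsf TP_\theta-Q_\theta\|$. The infimum is over Markov kernels that do not depend on $\theta$. Le Cam's distance $\Delta_M$ is the larger of the two deficiencies.

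**Theorem 3.1 (Global equivalence).** *Let Assumption 1 hold and let $F\in\mathfrak F$.*

*(i) There are radii $r_T\to\infty$, with $r_T=o(\sqrt T)$, such that $\Delta_M\big((\bar P_\theta^{\,r_T}),\mathcal G_T(\lambda_F)\big)\to0$ for every $M$.*

*(ii) $\Delta_M\big((P_{\theta,F}),\mathcal G_T^0(\lambda_F)\big)\to0$ for every $M$.*

*(iii) If $\lambda_T\to\lambda=(\Sigma,K)$ with $\Sigma\succ0$, then $\Delta_M\big(\mathcal G_T(\lambda_T),\mathcal G_T(\lambda)\big)\to0$ for every $M$.*

Part (i) says that an arbitrarily small neighborhood of $F$ already reduces the information to that of the benchmark. Comparing it with part (ii), the cost of not knowing $F$ is the $k$ numbers $\bar y^+$.

**Remark 3.1 (One nearly integrated predictor).** Put $v_t=uw_t$ and $\tilde v_t=v_t-\bar v$. With $h_t=h(\varepsilon_t)$ and $\lambda=\lambda_F$, expression (10) equals

$$\sum_t\big\{\tilde v_t'\ell(\varepsilon_t)-\tfrac12|\tilde v_t|^2_{J_F}\big\}+T\big\{\bar v'\Sigma_F^{-1}\bar\varepsilon-\tfrac12|\bar v|^2_{\Sigma_F^{-1}}\big\}.$$

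In the bivariate model, integrating out the intercept of the return equation reduces the last term to $T(\bar v_x\bar\varepsilon_x-\bar v_x^2/2)/\sigma_x^2$, up to a term free of the parameters. Under local-to-unity asymptotics, the result converges to the invariant log-likelihood in Theorem 3.3 of Werker and Zhou (2020).

### 3.2 An estimated likelihood

We approximate $h$ by a growing set of moment functions, following the idea of Newey (1988). Enumerate the functions $\cos(b'e)$ and $\sin(b'e)$, $b\in\mathbb Q^k$, and let $\psi$ be the vector of the first $N$. For $F\in\mathcal U_M$ define

$$\psi^\perp(e)=\psi(e)-E\psi(\varepsilon)-E[\psi(\varepsilon)\varepsilon']\Sigma_F^{-1}e,$$

$$D_N=E\nabla\psi^\perp(\varepsilon),\qquad V_N=\operatorname{Var}\psi^\perp(\varepsilon)+I/N,\qquad K_N(F)=D_N'V_N^{-1}D_N. \tag{12}$$

Put $\lambda_N(F)=(\Sigma_F,K_N(F))$. Let $\zeta_t$ be simulated i.i.d. $N(0,I_N)$ vectors, which we adjoin to the data. Then

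$$h_t^N=D_N'V_N^{-1}\{\psi^\perp(\varepsilon_t)+N^{-1/2}\zeta_t\}$$

has mean zero and variance $K_N(F)$, and is uncorrelated with $\varepsilon_t$.

**Lemma 3.1.** *$K_N(F)$ is nondecreasing in $N$ and weakly continuous in $F\in\mathcal U_M$. If $F\in\mathfrak F$, then $\operatorname{Var}(h(\varepsilon_t)-h_t^N)=K_F-K_N(F)$, and this matrix tends to zero as $N\to\infty$.*

Let $\hat\theta$ be the least squares estimator and $e_t$ its residuals. Let $\hat\lambda=(\hat\Sigma,\hat K)$, $\hat D$ and $\hat V$ be the above quantities evaluated at the empirical law of the residuals.

Let $\mathbb S$ be the set of nonsingular normal laws on $\mathbb R^{k\times m}$. Define $\hat S\in\mathbb S$ as the law whose log-density at $\hat\theta+b$ is, up to a constant,

$$\sum_t(b\tilde z_t)'\hat D'\hat V^{-1}\{\psi(e_t)+N^{-1/2}\zeta_t\}-\frac12\sum_t\big\{|bz_t|^2_{\hat\Sigma^{-1}}+|b\tilde z_t|^2_{\hat K}\big\}. \tag{13}$$

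If a required inverse does not exist, use fixed default values. Similarly, let $S^*\in\mathbb S$ be the benchmark likelihood, normalized to integrate to one in the parameter.

For $s\in\mathbb S$ expressed in local coordinates, write $q_s(u)=\log\{s(u)/s(0)\}$. Thus $q_{S^*}$ is exactly (10).

**Proposition 3.2.** *Fix $N$ and $M$, and let $\theta_T\in\Theta_T^M$ and $F_T\in\mathcal U_M$. Under $P_{\theta_T,F_T}$, we have $\hat\lambda-\lambda_N(F_T)=o_P(1)$, and the coefficients of the quadratic*

$$q_{\hat S}-\mathcal L_T(\,\cdot\,;h^N,\lambda_N(F_T))$$

*are $o_P(1)$. If $\lambda_N(F_T)$ and $\lambda_T$ have a common limit, then in local coordinates $\hat S$ merges with $S^*$ under $Q_{\theta_T,\lambda_T}$.*

### 3.3 From the data to a Gaussian sample

Give $\mathbb S$ the Hellinger distance $d_H$, normalized so that $d_H<1$. It induces the usual topology. Closed balls of radius less than one are compact, because the affinity with a fixed normal law vanishes at infinity.

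Affine maps act transitively on $\mathbb S$ and preserve $d_H$. They also preserve the measure $\nu=\det(H)^{-km/2}\,d\vartheta\,dH$, where $\vartheta$ is the mean and $H$ the precision matrix. Hence, for $\delta\in(0,1/2]$,

$$j_\delta(s,s')=v_\delta^{-1}\{1-d_H(s,s')/\delta\}_+$$

is a $\nu$-density in $s'$, with a normalizing constant $v_\delta$ that does not depend on $s$.

Let $U=(U_1,U_2)$ be a pair of random symmetric matrices with a continuous joint density supported on $\{0\preceq U_i\preceq I\}$. For $\varsigma\in(0,1]$, let $[\,\cdot\,]$ be a measurable rounding to rational symmetric matrices such that $\lambda\preceq[\lambda]\preceq\lambda+\varsigma(I,I)$, componentwise. Given $(N,\delta,\varsigma)$, transform the data as follows.

1. Compute $\hat\lambda$ and $\hat S$.
2. Draw $S^\dagger$ from $j_\delta(\hat S,\cdot)$, and independently set $\lambda^\dagger=[\hat\lambda+\varsigma U]$.
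3. Simulate independent data sets from $Q_{\vartheta,\lambda^\dagger}$, where $\vartheta$ is the mean of $S^\dagger$. Accept a data set with probability $\{1-d_H(S^*,S^\dagger)/\delta\}_+$, where $S^*$ is its normalized likelihood. Let $Y^\dagger$ be the first one accepted, or a fixed value if the acceptance probability is zero.

Conditioning on a perturbed, approximately sufficient statistic is the idea of approximate co-sufficient sampling (Barber and Janson, 2022) and of noisy approximate Bayesian computation (Fearnhead and Prangle, 2012). Here the statistic comes from one model and the simulated data from another. The acceptance probability can be very small, so we use the construction to prove attainability rather than as a practical algorithm.

**Theorem 3.2 (Adaptive transformation).** *Let Assumption 1 hold. There are sequences $N_T\to\infty$, $\delta_T\to0$ and $\varsigma_T\to0$, depending only on the known quantities in (1)–(2), with the following properties. Let $\Pi_{T,F}$ be the law of $[\lambda_{N_T}(F)+\varsigma_TU]$.*

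*(i) For every $M$,*

$$\sup_{\theta\in\Theta_T^M}\ \sup_{F\in\mathcal U_M}\ \big\|\operatorname{Law}_{\theta,F}(\lambda^\dagger,Y^\dagger)-\Pi_{T,F}(d\lambda)\,Q_{\theta,\lambda}(dY)\big\|\to0. \tag{14}$$

*(ii) If $F_T\to F$ regularly, the support of $\Pi_{T,F_T}$ shrinks to $\lambda_F$.*

Thus $Y^\dagger$ behaves as a benchmark sample drawn at the *true* $\theta$, with a known $\lambda^\dagger$ whose law is free of $\theta$. Part (i) does not require a density.

## 4 Eliminating the persistence parameters

By (14), any benchmark procedure can be applied to $(\lambda^\dagger,Y^\dagger)$. For losses in $[0,1]$, its risk is the $\Pi_{T,F}$-average of its benchmark risk up to a uniformly vanishing error. In particular, benchmark confidence sets keep their coverage. Conversely, Theorem 3.1(i) matches the locally averaged risk function of any procedure with a benchmark risk function. We spell this out for tests.

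### 4.1 The power envelope

Fix $M$ and $\alpha\in(0,1)$. Let $H_T\subset\Theta_T^M$ be any null hypothesis, and let $\Lambda_T$ be any probability measure on $\Theta_T^M$ that weights the alternatives. For example, $H_T$ may say that the return is unpredictable while leaving the predictor dynamics free. It may also specify a cointegration rank, Granger non-causality, or the value of an impulse response. Define

$$\mathrm{WAP}_T^*(\lambda)=\sup\Big\{\int Q_{\theta,\lambda}\varphi\,\Lambda_T(d\theta):\ \sup_{\theta\in H_T}Q_{\theta,\lambda}\varphi\le\alpha\Big\}, \tag{15}$$

where $\varphi$ ranges over benchmark tests and $Q\varphi$ denotes expectation.

This is a parametric problem with an explicit likelihood, of the kind treated by the least favorable distributions of Elliott et al. (2015). It covers stationary and nonstationary parameters together, so no switching rule is needed. The value $\mathrm{WAP}_T^*(\Sigma,0)$ is the envelope of the Gaussian autoregression with known variance.

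### 4.2 Putting it all together

For each rational $\lambda$, choose a level-$\alpha$ benchmark test $\varphi_{T,\lambda}$ within $1/T$ of the supremum in (15). Define

$$\hat\varphi_T=E\big[\varphi_{T,\lambda^\dagger}(Y^\dagger)\mid y_1,\dots,y_T\big].$$

**Theorem 4.1.** *Let Assumption 1 hold.*

*(i) (Size.) For every $M'$,*

$$\limsup_T\sup_{\theta\in H_T}\sup_{F\in\mathcal U_{M'}}P_{\theta,F}\hat\varphi_T\le\alpha.$$

*(ii) (Attainment.) If $F_T\to F$ regularly, in particular if $F_T=F\in\mathfrak F$, then*

$$\int P_{\theta,F_T}\hat\varphi_T\,\Lambda_T(d\theta)=\mathrm{WAP}_T^*(\lambda_F)+o(1).$$

*(iii) (Optimality.) Let $F\in\mathfrak F$. Every sequence of tests $\varphi_T$ with the size property in (i) satisfies*

$$\int\bar P_\theta^{\,r_T}\varphi_T\,\Lambda_T(d\theta)\le\mathrm{WAP}_T^*(\lambda_F)+o(1),$$

*and equality holds for $\hat\varphi_T$.*

*(iv) (Chernoff–Savage property.) For every $M'$, uniformly in $F\in\mathcal U_{M'}$,*

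$$\int P_{\theta,F}\hat\varphi_T\,\Lambda_T(d\theta)\ge\mathrm{WAP}_T^*(\Sigma_F,0)-o(1).$$

Part (iii) averages power over densities that converge to $f$. As usual with efficiency bounds, it does not exclude superefficiency at an isolated density.

### 4.3 Explosive roots

The restriction on the roots in (3) cannot be dropped. Consider $y_t=\gamma y_{t-1}+\varepsilon_t$ with $y_0=0$.

**Proposition 4.1.** *Let $F$ be uniform on $[-\sqrt3,\sqrt3]$. There are $\gamma>1$ and $\gamma_T\to\gamma$ such that*

$$\limsup_T\|P_{\gamma,F}-P_{\gamma_T,F}\|<\liminf_T\inf_\lambda\|Q_{\gamma,\lambda}-Q_{\gamma_T,\lambda}\|.$$

Markov kernels cannot increase total variation distance. Hence no transformation satisfies (14) on parameter sets containing $\gamma$ and $\gamma_T$. With explosive roots, Gaussian innovations need not be the least informative ones.

## 5 Conclusion

For non-explosive linear systems with i.i.d. innovations, the innovation law affects optimal inference only through its variance and its Fisher information. Ignorance of that law removes one sample mean from a Gaussian experiment, and the remaining information can be recovered without knowing the persistence. Semiparametric efficiency in these models thus reduces to a Gaussian decision problem. Explicit tuning rules, fast implementations and conditionally heteroskedastic innovations remain open.

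## References

Barber, R. F. and Janson, L. (2022). Testing goodness-of-fit and conditional independence with approximate co-sufficient sampling. *Annals of Statistics* 50.

Bickel, P. J. (1982). On adaptive estimation. *Annals of Statistics* 10.

Campbell, J. Y. and Yogo, M. (2006). Efficient tests of stock return predictability. *Journal of Financial Economics* 81.

Cavanagh, C. L., Elliott, G. and Stock, J. H. (1995). Inference in models with nearly integrated regressors. *Econometric Theory* 11.

Chernoff, H. and Savage, I. R. (1958). Asymptotic normality and efficiency of certain nonparametric test statistics. *Annals of Mathematical Statistics* 29.

Drost, F. C., Klaassen, C. A. J. and Werker, B. J. M. (1997). Adaptive estimation in time-series models. *Annals of Statistics* 25.

Elliott, G., Müller, U. K. and Watson, M. W. (2015). Nearly optimal tests when a nuisance parameter is present under the null hypothesis. *Econometrica* 83.

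Fearnhead, P. and Prangle, D. (2012). Constructing summary statistics for approximate Bayesian computation. *Journal of the Royal Statistical Society B* 74.

Grama, I. G. and Neumann, M. H. (2006). Asymptotic equivalence of nonparametric autoregression and nonparametric regression. *Annals of Statistics* 34.

Hall, P. and Heyde, C. C. (1980). *Martingale Limit Theory and Its Application*. Academic Press.

Hallin, M., van den Akker, R. and Werker, B. J. M. (2015). On quadratic expansions of log-likelihoods and a general asymptotic linearity result. In *Mathematical Statistics and Limit Theorems*. Springer.

Hallin, M., van den Akker, R. and Werker, B. J. M. (2016). Semiparametric error-correction models for cointegration with trends. *Journal of Econometrics* 190.

Holberg, C. and Ditlevsen, S. (2023). Uniform inference for cointegrated vector autoregressive processes. arXiv:2306.03632.

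Jansson, M. (2008). Semiparametric power envelopes for tests of the unit root hypothesis. *Econometrica* 76.

Jansson, M. and Moreira, M. J. (2006). Optimal inference in regression models with nearly integrated regressors. *Econometrica* 74.

Jeganathan, P. (1995). Some aspects of asymptotic theory with applications to time series models. *Econometric Theory* 11.

Kreiss, J.-P. (1987). On adaptive estimation in stationary ARMA processes. *Annals of Statistics* 15.

Le Cam, L. (1985). Sur l'approximation de familles de mesures par des familles gaussiennes. *Annales de l'I.H.P. Probabilités et Statistiques* 21.

Le Cam, L. (1986). *Asymptotic Methods in Statistical Decision Theory*. Springer.

Ling, S. and McAleer, M. (2003). On adaptive estimation in nonstationary ARMA models with GARCH errors. *Annals of Statistics* 31.

Magdalinos, T. and Petrova, K. (2025). Uniform inference with general autoregressive processes. Federal Reserve Bank of New York Staff Report 1151.

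Mikusheva, A. (2007). Uniform inference in autoregressive models. *Econometrica* 75.

Newey, W. K. (1988). Adaptive estimation of regression models via moment restrictions. *Journal of Econometrics* 38.

Rotar', V. I. (1979). Limit theorems for polylinear forms. *Journal of Multivariate Analysis* 9.

Simchowitz, M., Mania, H., Tu, S., Jordan, M. I. and Recht, B. (2018). Learning without mixing. *Conference on Learning Theory*.

Turán, P. (1984). *On a New Method of Analysis and Its Applications*. Wiley.

Werker, B. J. M. and Zhou, B. (2020). Semiparametric testing with highly persistent predictors. arXiv:2009.08291.

Zhou, B. (2023). Semiparametrically optimal cointegration test. arXiv:2305.08880.

Zhou, B., van den Akker, R. and Werker, B. J. M. (2019). Semiparametrically point-optimal hybrid rank tests for unit roots. *Annals of Statistics* 47.

## Appendix A. Auxiliaries

The first lemma is an elementary inequality of the type studied by Turán (1984).

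**Lemma A.1.** *Let $A$ be $p\times p$ with $\operatorname{spr}(A)\le1+M/T$, and let $g_j=XA^jY$ for arbitrary matrices $X$ and $Y$. For integers $b\ge1$ and $T\ge pb$,*

$$\sum_{0\le j<T}|g_j|^2\le C(p,M,b)\sum_{0\le j<T/b}|g_j|^2.$$

*Proof.* Put $l=\lfloor T/(pb)\rfloor\ge T/(2pb)$. The eigenvalues of $A^l$ have modulus at most $e^M$. The coefficients $c_i$ of its characteristic polynomial therefore satisfy $\sum_i|c_i|\le C_0:=(1+e^M)^p$. By the Cayley–Hamilton theorem,

$$g_{j+pl}=-\sum_{i=1}^pc_i\,g_{j+(p-i)l}.$$

Let $\beta_i$ be the $\ell_2$ norm of $(g_j)$ on the block $il\le j<(i+1)l$. Then $\beta_{i+p}\le C_0\max(\beta_i,\dots,\beta_{i+p-1})$, so $\beta_i\le C_0^i\max_{i'<p}\beta_{i'}$. The first $p$ blocks lie in $\{j<T/b\}$, and the first $2pb$ blocks cover $\{j<T\}$. ∎

Next, consider any experiment $(P_\vartheta)_{\vartheta\in\mathbb R^{k\times m}}$ of mutually absolutely continuous laws, with an $\mathbb S$-valued statistic $S$. We use two kernels.

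- *Blurring* draws $s'$ from $j_\delta(S,\cdot)$.
- *Reconstruction*, denoted $\mathsf R_\delta(\cdot\mid s')$, is the law proportional to $j_\delta(S,s')\,dP_\vartheta$, where $\vartheta$ is the mean of $s'$. It is arbitrary if that measure is zero.

For the benchmark, reconstruction is Step 3 of Section 3.3. Neither kernel depends on the true parameter. By affine invariance, both have the same form in local coordinates.

In local coordinates, let $u(s')$ be the mean of $s'$, and let $\mu_\delta$ be the law of the blurred statistic under $P_0$. Define

$$\rho(u,\mathcal C)=E_0\Big[1\{S\in\mathcal C\}\,\Big|\frac{dP_u}{dP_0}-e^{q_S(u)}\Big|\Big].$$

This is bounded, uniformly over experiments, for bounded $u$ and a given compact $\mathcal C$. It is zero for a benchmark with statistic $S^*$. Indeed, for large $T$ the statistic $S^*$ is almost surely well defined, since $\det W$ is a polynomial in the data that is nonzero by Proposition 2.2(iii).

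**Lemma A.2.**

*(i) If two sequences of $\mathbb S$-valued statistics merge, then for fixed $\delta$ the total variation distance between their blurred laws tends to zero.*

*(ii) For each compact $\mathcal C\subset\mathbb S$ there are compact sets $\mathcal C',\mathcal C''$ and a function $\omega$, with $\omega(\delta)\to0$ as $\delta\to0$, such that in every experiment*

$$\|P_0-\mathsf R_\delta\mu_\delta\|\le P_0(S\notin\mathcal C)+\omega(\delta)+v_\delta^{-1}\int_{\mathcal C'}\rho(u(s'),\mathcal C'')\,\nu(ds').$$

*Proof.* (i) Take a subsequence with common weak limit $S$. Both blurred densities converge pointwise to the probability density $s'\mapsto Ej_\delta(S,s')$. Apply Scheffé's lemma.

(ii) Let $\mathcal C'$ be the closed $1/2$-neighborhood of $\mathcal C$, and let $\mathcal C''$ be that of $\mathcal C'$. Each is compact, being covered by finitely many balls of radius $3/4$. With $u=u(s')$, define the finite measures

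$$d\alpha_{s'}=j_\delta(S,s')\,dP_0,\qquad d\beta_{s'}=e^{-q_{s'}(u)}j_\delta(S,s')\,dP_u.$$

Then $P_0=\int\alpha_{s'}\,\nu(ds')$. The total mass of $\alpha_{s'}$ is the density of $\mu_\delta$, and $\mathsf R_\delta(\cdot\mid s')$ is $\beta_{s'}$ normalized.

For two finite measures, the mass of the first times the total variation distance between their normalizations is at most their $L_1$ distance. Therefore

$$\|P_0-\mathsf R_\delta\mu_\delta\|\le\mu_\delta(\mathbb S\setminus\mathcal C')+\int_{\mathcal C'}E_0\Big[j_\delta(S,s')\Big|1-e^{-q_{s'}(u)}\frac{dP_u}{dP_0}\Big|\Big]\nu(ds').$$

The first term is at most $P_0(S\notin\mathcal C)$. Since $u$ is the mode of $s'$, we have $q_{s'}(u)\ge0$. The absolute value is thus at most

$$\big|1-e^{q_S(u)-q_{s'}(u)}\big|+\big|dP_u/dP_0-e^{q_S(u)}\big|.$$

When $s'\in\mathcal C'$ and $j_\delta(S,s')>0$, we have $S\in\mathcal C''$ and $d_H(S,s')\le\delta$. Uniform continuity on $\mathcal C''\times\mathcal C'$ then bounds the first summand by some $\omega(\delta)\to0$. To finish, use $\int j_\delta(S,s')\,\nu(ds')=1$ for the first summand and $j_\delta\le v_\delta^{-1}$ for the second. ∎

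## Appendix B. Proofs

Constants $C$ never depend on $T$ or on $\theta\in\Theta_T^M$, and $T$ is taken large. We write $E_{t-1}$ for expectation given the past.

### Proof of Proposition 2.1

Write $\Sigma=\Sigma_F$. By dominated convergence, the normalizing constant in (6) is $1+o(|\eta|)$ and the mean of $g_\eta$ is $-\eta+o(|\eta|)$. The function $x\mapsto\sqrt{1-\tanh x}$ is Lipschitz, with derivative $-1/2$ at zero. Hence, in $L_2$,

$$\sqrt{g_\eta}=\sqrt f\,(1-\tfrac12\eta'\Sigma^{-1}e)+o(|\eta|).$$

The function $f_\eta(\cdot-v)$ is $g_\eta$ translated by $v+\eta+o(|\eta|)$. Translation is a continuous group of isometries of $L_2$, and

$$\sqrt{f(\cdot-b)}=\sqrt f\,(1+\tfrac12b'\ell)+o(|b|).$$

Combining these expansions gives (7).

For small $\eta$, the ratio $g_\eta/f$ is positive and at most 3, and it tends to one pointwise. The location score of $g_\eta$ differs from $\ell$ by $O(|\eta|)$ uniformly. Dominated convergence now gives regular convergence. ∎

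### Proof of Proposition 2.2

Assumption 1(a) also holds with $A=A_0+GB$ in place of $A_0$, because the column span is unchanged. Suppose $v'\Gamma v=0$ with $v=(v_\tau',v_x')'$. Then $v_x'A^jG=0$ for $j<p$, so $v_x=0$. Assumption 1(b) then gives $v_\tau=0$. Thus $\Gamma$ is invertible.

Write

$$w_t=\mu_t+\sum_{i<t}\Psi_{t-1-i}\varepsilon_i,\qquad \mu_t=Ew_t,\qquad \Psi_j=\Gamma^{-1/2}\binom{0}{A^jG}.$$

The definition of $\Gamma$ says that

$$\sum_t\mu_t\mu_t'+\sum_{j\le T-2}(T-1-j)\Psi_j\Psi_j'=I_m. \tag{B.1}$$

Retain the terms with $j<T/2$ and apply Lemma A.1. This gives

$$\sum_{j<T}|\Psi_j|^2\le C/T. \tag{B.2}$$

**Part (i).** The bound on $E\sum_t|w_t|^2$ follows from (B.1). By (B.2) and the Marcinkiewicz–Zygmund inequality, $E|w_t-\mu_t|^{2+\kappa}\le CT^{-1-\kappa/2}$. Hence $\max_t|w_t-\mu_t|=o_P(1)$.

It remains to show that $\max_t|\mu_t|\to0$. Choose a bounded $a^\circ$ with $Ga^\circ=Ga$, and set $\tau_t=0$ for $t\le0$. Then

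$$\mu_t=\Gamma^{-1/2}\binom{\tau_t}{0}+\sum_{j\ge0}\Psi_ja^\circ\tau_{t-1-j}.$$

Let $\chi$ be the characteristic polynomial of $D_0$, and let $\mathsf S$ be the forward shift in $t$. We have $\chi(\mathsf S)\tau_t=0$ except for $1-d\le t\le0$. By (B.2),

$$|\chi(\mathsf S)\mu_t|\le CT^{-1/2},\qquad 1\le t\le T-d.$$

Suppose that $|\mu_{t_T}|\ge c>0$ along a subsequence. By (B.1), along a further subsequence the shifted sequences $(\mu_{t_T+i})_i$ converge pointwise on a half-line containing $i=0$. The limit is nonzero and square summable, and it solves $\chi(\mathsf S)\mu=0$. This is impossible: all roots of $\chi$ have modulus one, so no nonzero solution tends to zero in either direction.

**Part (ii).** The first moments of $\Xi_T$ are bounded, which gives tightness. For the comparison we use Lindeberg's replacement method, as in Rotar' (1979).

Write the centered $\alpha$th coordinate of $(w_t)_{t\le T}$ as $\sum_iH_{\alpha i}\varepsilon_i$, with $H_{\alpha i}\in\mathbb R^{T\times k}$, and put $H_\alpha=(H_{\alpha1},\dots,H_{\alpha T})$. By (B.1) and (B.2), $|H_\alpha|\le1$ and $|H_{\alpha i}|^2\le C/T$.

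The $(\alpha,\beta)$ entry of $W$ contains the diagonal sum $\sum_i\varepsilon_i'H_{\alpha i}'H_{\beta i}\varepsilon_i$, whose coefficients are $O(1/T)$. By the von Bahr–Esseen inequality with exponent $1+\kappa/2$, this sum equals its mean plus $o_P(1)$. The means under the two innovation laws differ by $o(1)$, so we replace the sum by the same constant in both versions.

Every coordinate of $\Xi_T$ now has the form

$$\text{constant}+\sum_ib_i'\xi_i+\sum_{i<l}\xi_i'B_{il}\xi_l.$$

Put $B_{li}=B_{il}'$, and let $\sigma_i^2$ be the sum over coordinates of $|b_i|^2+\sum_{l\ne i}|B_{il}|^2$. We bound the contributions to $\sigma_i^2$ in turn.

- The linear terms of $W$ contribute at most $C\sum_\alpha|H_{\alpha i}|^2\sum_t|\mu_t|^2\le C/T$.
- Its bilinear terms contribute at most $C\sum_{\alpha,\beta}|H_{\alpha i}'H_\beta|^2\le C/T$.
- The matrix $\sum_t\xi_tw_t'$ contributes at most $C|\mu_i|^2+C\sum_{j<T}|\Psi_j|^2$.

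Hence $\sigma_i^2\le C(T^{-1}+|\mu_i|^2)$. It follows that $\sum_i\sigma_i^2\le C$ and $\max_i\sigma_i\to0$.

Replace the $\xi_i$ by Gaussian vectors one at a time. At step $i$ the statistic is $Z_i+X_i\xi_i$, where $(Z_i,X_i)$ is independent of $\xi_i$ and of its replacement. The matrix $X_i$ is affine in the other variables, so $E|X_i|^{2+\kappa}\le C\sigma_i^{2+\kappa}$.

For a test function with three bounded derivatives, the second-order Taylor remainder at increment $x$ is at most $C\min(|x|^2,|x|^3)\le C|x|^{2+\kappa}$. The total change in expectation is therefore at most

$$C\sum_i\big\{\sigma_i^2|\operatorname{Var}\xi_i-\Omega|+\sigma_i^{2+\kappa}\big\}\to0.$$

For the last assertion of the proposition, approximate $h_t$ in $L_2$ by centered truncations. The statistic is linear in $h_t$, and $E|\sum_th_tw_t'|^2\le CE|h_1|^2$. The approximation is thus uniform in $T$, both for $\Xi_T$ and for its Gaussian counterpart.

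**Part (iii).** By (ii), we may assume that $\varepsilon_t\sim N(0,\Sigma)$ for a fixed $\Sigma\succ0$. The argument uses blocks and a net, in the spirit of Simchowitz et al. (2018).

Fix a unit vector $v$. Write $(v'w_t)_{t\le T}=\mu+H\zeta$ with $\zeta$ standard normal, and put $\sigma^2=|H|^2$. By (B.1), $|\mu|^2\ge1-C\sigma^2$. For $x>0$,

$$\begin{aligned}Ee^{-|\mu+H\zeta|^2/x}&=\det(I+2HH'/x)^{-1/2}e^{-\mu'(xI+2HH')^{-1}\mu}\\&\le\min\Big\{(1+2\sigma^2/x)^{-1/2},\ e^{-|\mu|^2/(x+2\sigma^2)}\Big\}.\end{aligned}\tag{B.3}$$

If $\sigma^2<\sqrt x$ and $x$ is small, the second bound is at most $e^{-1/(6\sqrt x)}$.

If $\sigma^2\ge\sqrt x$, take $b=4m+4$ consecutive time blocks of length $l=\lfloor T/b\rfloor$. Put $g_j=\Sigma^{1/2}\Psi_j'v$. Given the innovations preceding a block, the total variance of the $v'w_t$ in that block is

$$\sum_{j\le l-2}(l-1-j)|g_j|^2\ge\frac T{4b}\sum_{j<T/(2b)}|g_j|^2\ge c\sigma^2,$$

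by Lemma A.1. The first bound in (B.3) holds for any mean, so it can be applied conditionally to each block in turn. This gives

$$Ee^{-v'Wv/x}\le(1+2c\sigma^2/x)^{-b/2}\le Cx^{m+1}.$$

In both cases, $P(v'Wv\le4x)\le Cx^{m+1}$.

Take an $x$-net of the unit sphere with at most $(3/x)^m$ points. If $\lambda_{\min}(W)\le x$ and $\operatorname{tr}W\le1/x$, then some net point satisfies $|W^{1/2}v|\le2\sqrt x$. The union bound and Markov's inequality give $P(\lambda_{\min}(W)\le x)\le Cx$. ∎

### Proof of Proposition 3.1

The expansion follows a standard argument (compare Hallin et al., 2015). Put $v_t=uw_t$ and

$$1+X_t=\{f_{\eta/\sqrt T}(\varepsilon_t-v_t)/f(\varepsilon_t)\}^{1/2},\qquad g_t=v_t'\ell(\varepsilon_t)+T^{-1/2}\eta'h(\varepsilon_t).$$

Then $L_T=\prod_t(1+X_t)^2$ and $2E_{t-1}X_t=-E_{t-1}X_t^2$. By Proposition 2.2(i),

$$\max_t|v_t|=o_P(1),\qquad\sum_t|v_t|^2=O_P(1). \tag{B.4}$$

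Together with (7), this gives

$$\sum_tE_{t-1}(X_t-g_t/2)^2=o_P(1),\qquad \mathcal Q:=\sum_tE_{t-1}g_t^2=O_P(1),$$

and the conditional Lindeberg condition for $g_t$ and $X_t$.

Under that condition, and with tight conditional variance, a martingale's sum of squares equals its conditional variance plus $o_P(1)$ (Hall and Heyde, 1980, Theorem 2.23). Using also Lenglart's inequality, we obtain

$$2\sum_tX_t=\sum_tg_t-\mathcal Q/4+o_P(1),\qquad\sum_tX_t^2=\mathcal Q/4+o_P(1),\qquad\max_t|X_t|=o_P(1).$$

Hence $\log L_T=\sum_tg_t-\mathcal Q/2+o_P(1)$. Now

$$g_t=v_t'\Sigma_F^{-1}\varepsilon_t+(v_t+\eta/\sqrt T)'h_t,$$

and the two summands are conditionally uncorrelated by (5). Splitting $v_t+\eta/\sqrt T$ into its sample mean and its deviation $u\tilde w_t$ gives (11).

For uniform integrability, let $P'$ be the perturbed law. Since $E[L_T1\{L_T>x\}]=P'(L_T>x)$, it suffices to show that $L_T$ is tight under $P'$.

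We first check (B.4) under $P'$. Let $w_t^\circ$ be the normalized regressors that $\theta_T$ would generate from the innovations of $P'$. Proposition 2.2(i) applies to them, and

$$w_t=w_t^\circ+\sum_{i<t}\Psi_{t-1-i}uw_i.$$

By (B.2), $|w_t-w_t^\circ|^2\le CT^{-1}\sum_{i<t}|w_i|^2$. The discrete Gronwall inequality gives $\sum_t|w_t|^2\le C\sum_t|w_t^\circ|^2$. Hence (B.4) holds under $P'$.

Put $X_t^\prime=(1+X_t)^{-1}-1$, and let $E'_{t-1}$ denote conditional expectation under $P'$. Then

$$E'_{t-1}(X_t')^2=E_{t-1}X_t^2=-2E'_{t-1}X_t',\qquad P'_{t-1}(X_t'<-\tfrac12)\le4E_{t-1}\big[X_t^2\,1\{X_t>1\}\big].$$

The conditional expectations on the right are fixed functions of $(v_t,\eta/\sqrt T)$. By (7) and (B.4), under $P'$ the first sums to $O_P(1)$ and the second to $o_P(1)$.

Thus $\sum_tX_t'$ and $\sum_t(X_t')^2$ are tight, and $\min_tX_t'\ge-1/2$ with probability tending to one. It follows that $\log L_T=-2\sum_t\log(1+X_t')$ is tight under $P'$. ∎

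### Proof of Lemma 3.1

We have

$$v'K_Nv=\max_b\big\{2b'D_Nv-b'\operatorname{Var}(\psi^\perp)b-|b|^2/N\big\}.$$

Appending a zero to $b$ proves monotonicity. Continuity holds because second moments are uniformly integrable on $\mathcal U_M$.

For $F\in\mathfrak F$, integration by parts gives $E\psi^\perp h'=E\psi^\perp\ell'=D_N$. Hence $Eh_t^Nh(\varepsilon_t)'=K_N$, which proves the variance formula. Moreover,

$$v'(K_F-K_N)v=\min_b\big\{E(v'h-b'\psi^\perp)^2+|b|^2/N\big\}.$$

Trigonometric polynomials with rational frequencies are dense in $L_2(F)$, and $v'h$ is orthogonal to $1$ and $\varepsilon$. The minimum therefore tends to zero. ∎

### Proof of Proposition 3.2

By compactness we may pass to a subsequence on which $F_T$ converges. The local coordinate of $\hat\theta$ is

$$\hat u=\Big(\sum_t\varepsilon_tw_t'\Big)W^{-1}=O_P(1),$$

by Proposition 2.2. Since $e_t=\varepsilon_t-\hat uw_t$, we have $\max_t|e_t-\varepsilon_t|=o_P(1)$. The law of large numbers, which is uniform on $\mathcal U_M$, then gives consistency of $\hat\Sigma$, $\hat D$, $\hat V$ and $\hat K$.

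Taylor's formula gives

$$\sum_t\psi^\perp(e_t)w_t'=\sum_t\psi^\perp(\varepsilon_t)w_t'-D_N\hat uW+o_P(1). \tag{B.5}$$

Indeed, the second-order remainder is $O_P(\sum_t|w_t|^3)=o_P(1)$. Replacing $\nabla\psi^\perp(\varepsilon_t)$ by $D_N$ leaves entries of the form $\sum_ta_tw_tw_t'$, with $a_t$ a bounded martingale difference, multiplied by entries of $\hat u$. These sums have conditional variance $O(\sum_t|w_t|^4)=o_P(1)$.

By (8), relation (B.5) also holds with $\tilde w_t$ in place of $w_t$ and $\tilde W=\sum_t\tilde w_t\tilde w_t'$ in place of $W$. Since $\sum_t\tilde w_t=0$ and $\sum_te_t\tilde w_t'=0$, its left side then equals $\sum_t\psi(e_t)\tilde w_t'$. So the gradient of $q_{\hat S}$ at $\hat u$ is

$$\sum_th_t^N\tilde w_t'-K_N\hat u\tilde W+o_P(1).$$

Up to the remainder, this is the gradient of $\mathcal L_T(\cdot;h^N,\lambda_N)$ at $\hat u$, because the part involving $\Sigma^{-1}$ has zero gradient there. The Hessians also agree up to $o_P(1)$, and both quadratics vanish at zero. This proves the expansion.

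Finally, the coefficients of (10) are continuous functions of $(\Xi_T,\lambda)$, and its precision matrix is at least $W\otimes\Sigma^{-1}$. Apply Proposition 2.2 to $(\varepsilon_t,h_t^N)$ and to the benchmark, with $\Omega=\operatorname{diag}(\Sigma,K)$ given by the common limit. This yields tightness in $\mathbb S$ and merging. ∎

### Proof of Theorem 3.1

**A common step.** Suppose that the statistic of some experiment merges with the statistic $S^*$ of a benchmark along every sequence $\theta_T\in\Theta_T^M$. Let $\bar\rho(u,\mathcal C)$ be an upper bound for $\limsup_T\sup_\theta\rho(u,\mathcal C)$ in that experiment.

Fix $\epsilon>0$. Tightness along every sequence gives a compact set that contains $S^*$ with probability at least $1-\epsilon$, for all large $T$ and all $\theta\in\Theta_T^M$. Let $\mathcal C$ be a compact neighborhood of this set.

Map either experiment to the other by blurring its statistic and then applying the reconstruction kernel of the target. Lemma A.2 and Fatou's lemma give

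$$\limsup_T\Delta_M\le\epsilon+\omega(\delta)+v_\delta^{-1}\int_{\mathcal C'}\bar\rho(u(s'),\mathcal C'')\,\nu(ds'). \tag{B.6}$$

In particular, $\Delta_M\to0$ when $\bar\rho=0$. Adjoining the variables $\zeta_t$ does not change an experiment, since their law is free of $\theta$.

**Part (iii).** The two statistics merge by Proposition 2.2, and $\bar\rho=0$.

**Part (ii).** As $F$ is known, we may use the statistic $S^0$ whose log-density at $\hat\theta+b$ is, up to a constant,

$$\sum_t(bz_t)'D_N'V_N^{-1}\{\psi^\perp(e_t)+N^{-1/2}\zeta_t\}-\frac12\sum_t|bz_t|^2_{\Sigma_F^{-1}+K_N}.$$

By (B.5), $q_{S^0}=\mathcal L_T^0(\cdot;h^N,\lambda_N(F))+o_P(1)$ for fixed $N$. By Lemma 3.1,

$$E\Big|\sum_t\{h_t^N-h(\varepsilon_t)\}w_t'\Big|^2\le C\operatorname{tr}(K_F-K_N), \tag{B.7}$$

which tends to zero as $N\to\infty$.

So if $N$ grows slowly enough with $T$, then $q_{S^0}=\mathcal L_T^0(\cdot;h,\lambda_F)+o_P(1)$, uniformly in $\theta$. Proposition 2.2 gives merging with the normalized likelihood of $\mathcal G_T^0(\lambda_F)$. Proposition 3.1 with $\eta=0$, including its uniform integrability, gives $\bar\rho=0$.

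**Part (i).** By Proposition 3.2, (B.7) and (8), we can let $N$ grow so slowly that, uniformly in $\theta$,

$$q_{\hat S}=\mathcal L_T(\cdot;h,\lambda_F)+o_P(1),\qquad\hat\Sigma=\Sigma_F+o_P(1)$$

under $P_{\theta,F}$. Fix $r\ge1$ and a sequence $\theta_T$. Below, $E$ and $o_P$ refer to $P_{\theta_T,F}$.

The remainder in (11) can be integrated. That is, for fixed $u$ and any ball $\mathcal B$,

$$\int_{\mathcal B}\Big|L_T(u,\eta)-e^{\mathcal L_T(u;h,\lambda_F)+\mathcal M_T(\eta+\sqrt Tu\bar w)}\Big|\,d\eta=o_P(1). \tag{B.8}$$

To see this, restrict to an event of probability close to one on which the exponent is bounded over $\mathcal B$. There the integrand tends to zero in mean for each $\eta$, by uniform integrability, and its mean is bounded. Dominated convergence applies.

*Merging.* For bounded continuous $g$ on $\mathbb S$,

$$\bar P^{\,r}_{\theta_T}g(\hat S)=E\Big[g(\hat S)\int L_T(0,\eta)\,\pi_r(d\eta)\Big].$$

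The inner integral is uniformly integrable. By (B.8), it equals $\int e^{\mathcal M_T(\eta)}\pi_r(d\eta)+o_P(1)$, and this last integral is a continuous function of $\sqrt T\bar h$.

By Proposition 2.2, the pair $(\hat S,\sqrt T\bar h)$ merges with its Gaussian counterpart. In that counterpart, $\bar h$ is independent of $(\varepsilon_t)$ and of $(h_t-\bar h)$, and hence of $S^*$. Also $e^{\mathcal M_T(\eta)}$ has mean one there. Therefore $\hat S$ under $\bar P^{\,r}_{\theta_T}$ merges with $S^*$ under $Q_{\theta_T,\lambda_F}$.

*Approximate sufficiency.* For the mixture experiment, $\rho(u,\mathcal C)=EZ_T$, where

$$Z_T=1\{\hat S\in\mathcal C\}\Big|\int L_T(u,\eta)\,\pi_r(d\eta)-e^{q_{\hat S}(u)}\int L_T(0,\eta)\,\pi_r(d\eta)\Big|.$$

The sequence $Z_T$ is uniformly integrable.

The precision of $\hat S$ is at least $W\otimes\hat\Sigma^{-1}$. So on $\{\hat S\in\mathcal C\}$, outside an event of vanishing probability, both $|\sqrt Tu\bar w|$ and $e^{q_{\hat S}(u)}$ are at most a constant $\beta=\beta(u,\mathcal C)$. This constant is locally bounded in $u$ and does not depend on $r$.

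Let $\mathcal B_r$ be the ball of radius $r$. If it is translated by at most $\beta$, its symmetric difference with $\mathcal B_r$ lies in the shell $\mathcal A=\{\eta:\ r-\beta\le|\eta|\le r+\beta\}$. Using (B.8), a change of variables, and (B.8) again,

$$Z_T\le\frac{\beta}{\operatorname{vol}\mathcal B_r}\int_{\mathcal A}e^{\mathcal M_T(\eta)}d\eta+o_P(1)=\frac{\beta}{\operatorname{vol}\mathcal B_r}\int_{\mathcal A}L_T(0,\eta)\,d\eta+o_P(1).$$

Since $EL_T(0,\eta)=1$, uniform integrability gives

$$\limsup_TEZ_T\le\beta\,\frac{\operatorname{vol}\mathcal A}{\operatorname{vol}\mathcal B_r}\le\frac{C(u,\mathcal C)}r,$$

with $C(u,\mathcal C)$ locally bounded in $u$.

The set $\mathcal C$ in (B.6) does not depend on $r$. Let $r\to\infty$, then $\delta\to0$, then $\epsilon\to0$. We obtain

$$\lim_{r\to\infty}\limsup_T\Delta_M\big((\bar P_\theta^{\,r}),\mathcal G_T(\lambda_F)\big)=0.$$

The parameter sets increase with $M$. A diagonal choice therefore gives one sequence $r_T\to\infty$, with $r_T=o(\sqrt T)$, that works for every $M$. ∎

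### Proof of Theorem 3.2

Fix $M$, and take $N=M$. Let $\mu_{\theta,F}$ be the law of $S^\dagger$ under $P_{\theta,F}$, and let $\mu^*_{\theta,\lambda}$ be the law of the blurred $S^*$ under $Q_{\theta,\lambda}$. Let $\Pi_F$ be the law of $[\lambda_N(F)+\varsigma U]$.

The distance in (14), at tuning $(N,\delta,\varsigma)$, is at most $e_1+e_2+e_3$, where

$$\begin{aligned}e_1&=\sup\|\operatorname{Law}_{\theta,F}(S^\dagger,\lambda^\dagger)-\mu_{\theta,F}\otimes\Pi_F\|,\\ e_2&=\sup\|\mu_{\theta,F}-\mu^*_{\theta,\lambda}\|,\\ e_3&=\sup\|\mathsf R_{\delta,\lambda}\,\mu^*_{\theta,\lambda}-Q_{\theta,\lambda}\|.\end{aligned}$$

Here $\mathsf R_{\delta,\lambda}$ is the reconstruction kernel of $\mathcal G_T(\lambda)$. The suprema run over $\theta\in\Theta_T^M$, $F\in\mathcal U_M$ and $\lambda_N(F)\preceq\lambda\preceq\lambda_N(F)+2\varsigma(I,I)$. For all $\varsigma\le1$, these values of $\lambda$ lie in one compact set.

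*The term $e_3$.* By Proposition 2.2, $S^*$ is asymptotically tight, uniformly over $\theta$ and over that compact set. Lemma A.2(ii), with $\rho=0$, shows that $\limsup_Te_3\to0$ as $\delta\to0$, uniformly in $\varsigma$.

*The term $e_2$.* For fixed $\delta$, we have $\limsup_Te_2\to0$ as $\varsigma\to0$. Otherwise there would be a sequence with $T\to\infty$ along which $\lambda_N(F_T)$ and $\lambda_T$ have a common limit, while the blurred laws stay apart. This contradicts Proposition 3.2 and Lemma A.2(i).

*The term $e_1$.* Fix $\delta$ and $\varsigma$. Take a subsequence on which $\hat S\Rightarrow S$ in local coordinates and $\lambda_N(F_T)\to\lambda$. Let $p_\varsigma$ be the density of $\varsigma U$. The density of $(S^\dagger,\hat\lambda+\varsigma U)$ at $(s',l)$ is

$$E\big[j_\delta(\hat S,s')\,p_\varsigma(l-\hat\lambda)\big]\to Ej_\delta(S,s')\cdot p_\varsigma(l-\lambda).$$

The density of the product of $\mu_{\theta_T,F_T}$ and the law of $\lambda_N(F_T)+\varsigma U$ has the same limit. Scheffé's lemma applies, and rounding cannot increase the distance. Hence $e_1\to0$.

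We can therefore choose $\delta_M,\varsigma_M\le1/M$ and a strictly increasing sequence $T_M$ such that $e_1+e_2+e_3\le1/M$ for all $T\ge T_M$. Use the tuning $(M,\delta_M,\varsigma_M)$ when $T_M\le T<T_{M+1}$. As $\Theta_T^M$ and $\mathcal U_M$ increase with $M$, this proves (i).

For (ii), fix $N$. By Lemma 3.1, for large $T$,

$$K_N(F_T)\preceq K_{N_T}(F_T)\preceq K_{F_T}.$$

The left side tends to $K_N(F)$ and the right side to $K_F$. Letting $N\to\infty$ gives $\lambda_{N_T}(F_T)\to\lambda_F$. Since $\varsigma_T\to0$, the claim follows. ∎

### Proof of Theorem 4.1

Suppose that a kernel maps one experiment to another with total variation error at most $\epsilon$. It carries a level-$\alpha$ test of the second to a test of the first with level $\alpha+\epsilon$, and changes power by at most $\epsilon$. Multiplying the new test by $\alpha/(\alpha+\epsilon)$ restores the level, at a further cost of at most $\epsilon/\alpha$. Theorem 3.1(iii) therefore implies

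$$\mathrm{WAP}_T^*(\lambda_T)-\mathrm{WAP}_T^*(\lambda)\to0\quad\text{whenever }\lambda_T\to\lambda. \tag{B.9}$$

Part (i) follows from (14), since every $\varphi_{T,\lambda}$ has level $\alpha$. Also by (14), uniformly in $F\in\mathcal U_{M'}$,

$$\int P_{\theta,F}\hat\varphi_T\,\Lambda_T(d\theta)=\int\mathrm{WAP}_T^*(\lambda)\,\Pi_{T,F}(d\lambda)+o(1). \tag{B.10}$$

Part (ii) follows from (B.9), (B.10) and Theorem 3.2(ii).

For (iii), Proposition 2.1 places all the laws $F_{\eta/\sqrt T}$ with $|\eta|\le r_T$ in one class $\mathcal U_{M'}$, for large $T$. Hence $\sup_{H_T}\bar P_\theta^{\,r_T}\varphi_T\le\alpha+o(1)$. Transfer $\varphi_T$ to $\mathcal G_T(\lambda_F)$ by Theorem 3.1(i), and rescale it as above. This gives the bound. Equality for $\hat\varphi_T$ follows from (ii), which applies to every sequence $F_{\eta_T/\sqrt T}$ with $|\eta_T|\le r_T$.

For (iv), ignoring the side regression shows that $\mathrm{WAP}_T^*(\Sigma,K)\ge\mathrm{WAP}_T^*(\Sigma,0)$. Under $\Pi_{T,F}$, the variance component is within $O(\varsigma_T)$ of $\Sigma_F$. These matrices range over a compact set of positive definite matrices. Now apply (B.9) with $K=0$, and (B.10). ∎

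### Proof of Proposition 4.1

Put $\gamma_T=\gamma+c\gamma^{2-T}$, with $c>0$ and $\gamma\ge2$. The two conditional laws of $y_t$ differ by the shift $v_t=(\gamma_T-\gamma)y_{t-1}$. Under $\gamma$, with unit innovation variance,

$$E|v_T-c\varepsilon_1|+\sum_{t<T}E|v_t|\le Cc/\gamma.$$

The total variation distance between two joint laws is at most the sum of the expected distances between their conditional laws. It is at least the last of these terms minus the sum of the others.

For the uniform law, a shift $v$ gives distance at most $|v|/(2\sqrt3)$, and $E|\varepsilon_1|=\sqrt3/2$. Hence

$$\|P_{\gamma,F}-P_{\gamma_T,F}\|\le c/4+Cc/\gamma.$$

For the standard normal law, a shift $v$ gives distance $|v|/\sqrt{2\pi}+O(|v|^3)$, which is a Lipschitz function of $v$. Also $E|\varepsilon_1|=\sqrt{2/\pi}$. The distance between the two Gaussian autoregressions does not depend on $\Sigma$, by scaling, and adding the side regression cannot decrease it. Hence

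$$\inf_\lambda\|Q_{\gamma,\lambda}-Q_{\gamma_T,\lambda}\|\ge c/\pi-Cc^3-Cc/\gamma.$$

Since $1/\pi>1/4$, it suffices to take $c$ small and $\gamma$ large. ∎
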